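\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rmk}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gl}{\mathfrak{g}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\rp}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\osc}{osc}

\title{Hörmander's theorem without Malliavin calculus: densities for equations driven by discrete chaos}
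\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider differential equations driven by trigonometric chaos processes of any order $q\geq1$. These are built from independent sub-Gaussian variables whose laws are otherwise arbitrary, and may be purely atomic. We prove that the law of the solution is absolutely continuous on the open set where Hörmander's bracket condition holds. The density is smooth there as soon as the Lipschitz constant of the flow has a moment of some positive order, which is automatic for $q=1$ and for additive noise. In particular, Hörmander's theorem remains true when the Gaussian coefficients in Wiener's series for Brownian motion are replaced by random signs. This noise has no differential structure and is determined by its increments on any time interval. In place of integration by parts, the proof uses exponential sum estimates along resonant frequencies.
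\end{abstract}

\section{Introduction}

Our object of study is the equation
\begin{equation}\label{eq:SDE}
X_t=x_0+\int_0^tV_0(X_s)\,ds+\sum_{\ell=1}^m\int_0^tV_\ell(X_s)\,dF^\ell_s,
\end{equation}
in the following setting:
\begin{itemize}
\item $x_0\in\R^d$, and $V_0,\dots,V_m$ are smooth vector fields on $\R^d$;
\item the driving process is the chaos of order $q\ge 1$ and regularity $H$ given, for $0\le t\le\pi$, by
\begin{equation}\label{eq:F}
F^\ell_t=\sum_{0\le n_1<\dots<n_q}\xi^\ell_{n_1}\cdots\xi^\ell_{n_q}\int_0^t\prod_{j=1}^q\frac{\cos(n_js)}{\jb{n_j}^{\alpha}}\,ds,\qquad \alpha=\frac12-\frac{1-H}{q},
\end{equation}
where $\jb n=\max(1,|n|)$, and either $H\in(\frac12,1)$ or $(q,H)=(1,\frac12)$;
\item the $\xi_n^\ell$ are independent random variables, for instance random signs;
\item the integrals are Young integrals if $H>\frac12$, and rough integrals if $H=\frac12$.
\end{itemize}
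For $(q,H)=(1,\frac12)$ and suitably normalised Gaussian coefficients, \eqref{eq:F} is Wiener's series for Brownian motion and \eqref{eq:SDE} is a Stratonovich equation. For $H>\frac12$, it is the homogeneous sum, in the terminology of \cite{NPR}, obtained by discretising the frequencies in the spectral representation of the Hermite process of order $q$.

In the Brownian case, Hörmander's theorem \cite{Hor} gives $X_t$ a smooth density wherever the brackets of the vector fields span $\R^d$. The probabilistic approach of Malliavin \cite{Mal}, developed by Kusuoka and Stroock \cite{KS}, was later extended to fractional Brownian motion \cite{BH,HP}, to Gaussian rough paths \cite{CF,CHLT} and, in particular, to Gaussian Fourier series \cite{FGGR}. Non-Gaussian drivers have been considered more recently. Yang studied Markovian rough paths \cite{Y1} and Wiener chaos processes \cite{Y2}, and Moldavskaya \cite{Mol} obtained smooth densities for Hermite processes and their Wiener integrals. Our starting point is the work of Loosveldt, Nachit and Nourdin \cite{LNN} on absolute continuity for elliptic equations driven by a Wiener chaos. In all these works the noise, Gaussian or not, lives on a Gaussian space, and the density comes from differentiating on that space. Extensions of the calculus to other independent variables, such as \cite{BC,Rey}, require their laws to have an absolutely continuous component.

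The aim of this paper is to show that, for the processes \eqref{eq:F}, hypoellipticity needs no smoothness of the underlying randomness. Assume only that the $\xi_n^\ell$ are centred and uniformly sub-Gaussian, with variances bounded from below. Let $0<t<\pi$, and let $\U$ be the open set on which the parabolic bracket condition holds. Theorem \ref{thm:main} states that the law of $X_t$ is absolutely continuous on $\U$, for every order $q$. It also states that the density is $C^\infty$ on $\U$ if $q=1$, if the noise is additive or, more generally, if the Lipschitz constant of the flow has a moment of some positive order. We know of no earlier Hörmander theorem for a continuous noise generated by purely atomic variables.

With random signs, two familiar mechanisms are missing. There is no integration by parts. There is also no local non-determinism, since the past may determine the whole future (Proposition \ref{prop:szego}). One therefore cannot extract the smoothing from a last short time interval, as in \cite{FP}. We estimate the characteristic function directly, using sparse families of high frequencies whose resonances produce the brackets. Several ingredients have precedents. Diaconis and Hough \cite{DH,Hou} and Bénard and Breuillard \cite{BB} used repeated Cauchy--Schwarz inequalities to prove local limit theorems for possibly discrete random walks on nilpotent groups. The generation of brackets by resonant oscillations \cite{SL} and the change of variables of Lemma \ref{lem:gauge}, a form of Goh's transformation \cite{Goh}, come from control theory. The use of short-time Taylor expansions and of the linear independence of iterated integrals goes back to \cite{KS}.

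Section \ref{sec:back} collects the background and describes the strategy. Section \ref{sec:tools} provides two tools, from which Section \ref{sec:decay} derives the central Fourier estimate. The main theorem is proved in Section \ref{sec:density} and applied to Wiener's series in Section \ref{sec:wiener}.

The constants $c,C>0$ may change from line to line, and depend on the laws of the $\xi_n^\ell$ only through the constant in hypothesis $\mathbf{(H_2)}$ below. We write $O(\lambda^{-\infty})$ for a quantity that is $O(\lambda^{-A})$ for every $A$, and $x_{s,u}=x_u-x_s$.

\section{Background and strategy}\label{sec:back}

\subsection{Brackets, signatures and rough paths}

Given $K\geq1$, let $\mathcal T$ be the tensor algebra on the letters $e_0,\dots,e_m$, truncated above degree $K$, and let $\gl\subset\mathcal T$ be the Lie algebra that they generate. We call $e_1,\dots,e_m$ the noise letters. Let $\ga$ (resp.\ $\ga_2$) be the ideal spanned by the brackets containing at least one (resp.\ two) noise letters, a letter being a bracket of length one. Then $\ga=\ga_1\oplus\ga_2$, where $\ga_1$ has the basis
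\[e_{\ell,j}=\ad_{e_0}^je_\ell,\qquad 1\le\ell\le m,\quad 0\le j<K.\]
We complete it to a basis of $\ga$ by brackets belonging to $\ga_2$. Replacing each $e_\ell$ by $V_\ell$ turns a word $w$ into a differential operator $V_w$, and a bracket $U$ into a vector field $V_U$.

We identify $x\in\R^m$ with $\sum_\ell x^\ell e_\ell$. The \emph{signature} of a path $x:[0,1]\to\R^m$ is the solution $S=\sum_wS^ww$, with values in $\exp\gl$, of $dS=S(e_0\,ds+dx)$, $S_0=1$. Writing $\ad_w=\ad_{w_1}\cdots\ad_{w_k}$, we have
\begin{equation}\label{eq:Ad}
\Ad_{S_s}U:=S_sUS_s^{-1}=\sum_wS^w_s\ad_wU .
\end{equation}

If $H=\frac12$, we set $\gamma=0.49$ and $\delta=0.009$. If $H>\frac12$, we fix $\gamma\in(\frac12,H)$ and $0<\delta<\min(0.009,H-\gamma)$. We denote by $\|\cdot\|_\gamma$ the Hölder seminorm, and by $\rp{\cdot}$ and $d_\gamma$ the homogeneous norm and the inhomogeneous distance on geometric $\gamma$-Hölder rough paths. For $\gamma>\frac12$ both come from $\|\cdot\|_\gamma$. We use the following facts; see \cite[Chapters 9--11]{FV} for the first two.
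\begin{enumerate}[(R1)]
\item The iterated integrals of order $k$ of $x$ over $[s,u]$ are bounded by $C_k\rp x^k|u-s|^{k\gamma}$. They are locally Lipschitz functions of $x$ for $d_\gamma$, with a constant that is polynomial in the norms.
\item For vector fields in $C_b^\infty$, the equation driven by $x$ has a flow, which depends continuously on $x$. If the fields are multiplied by factors at most $a\le1$, the step-$K$ Euler approximation on $[0,1]$ has error at most $C(a(1+\rp x))^{K+1}$. If $h$ has bounded variation, the flow driven by $x+h$ has Lipschitz constant at most $\exp C(1+\rp x^{1/\gamma}+\|h\|_{1\text{-var}})$, as one sees by cutting time into intervals on which both paths have size at most one.
\item (Norris lemma, \cite[Theorem 3.1]{HP}.) Let $x$ be a $\gamma_0$-Hölder rough path on $[0,1]$, with $\frac13<\gamma_0<\frac12$, and let $\theta<2\gamma_0$. Suppose that $\sup_{|u-s|\le h}|v\cdot x_{s,u}|>L_\theta h^\theta$ for all $s$, all $h\le\frac12$ and all unit vectors $v$. If $Z=\int_0^\cdot A\,dx+\int_0^\cdot B\,ds$, then $\|A\|_\infty+\|B\|_\infty\le C\mathcal R^C\|Z\|_\infty^c$. Here $\mathcal R$ is the sum of $1+L_\theta^{-1}$, the rough path norm of $x$, the controlled norm of $A$ and the $C^{\gamma_0}$ norm of $B$.
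\end{enumerate}

\subsection{The driving process and the standing hypotheses}

We work under the following two assumptions.
\begin{center}
$\mathbf{(H_1)}$ $V_0,\dots,V_m$ are bounded, together with their derivatives of all orders.
\end{center}
\begin{center}
$\mathbf{(H_2)}$ The $\xi_n^\ell$ are independent and centred and, for some $c_0>0$,\\ $\E[(\xi_n^\ell)^2]\ge c_0$ and $\E[\exp(c_0(\xi_n^\ell)^2)]\le2$ for all $\ell,n$.
\end{center}
The \emph{Hörmander set} $\U$ is the open set of points at which $V_1,\dots,V_m$ and the iterated brackets of $V_0,\dots,V_m$ of length at least two span $\R^d$.

We call a pair $(\ell,n)$ a \emph{mode}, of frequency $n$. For a finite set $A$ of modes, let $F^A$ be the smooth path obtained by setting the other variables to zero. We write $F^{<N}$ when $A=\{n<N\}$. Let $\sigma^{A,\ell}_r(s)$ be the $r$th elementary symmetric function of the numbers $\jb n^{-\alpha}\xi_n^\ell\cos(ns)$, $(\ell,n)\in A$, so that $\dot F^{A,\ell}=\sigma_q^{A,\ell}$. We also need the twisted paths
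\[W^{A,\ell,r,\omega}=\int_0^\cdot e^{i\omega s}\sigma_r^{A,\ell}(s)\,ds,\qquad 0\le r\le q,\quad\omega\in\Z .\]
The \emph{rescaling} of a path $x$ on an interval $I=[a,a+h]\subset[0,\pi]$ is the path $s\mapsto h^{-H}x_{a,a+hs}$ on $[0,1]$. Put $\delta'=\delta$ if $H>\frac12$, and $\delta'=0$ if $H=\frac12$.

\begin{Lemma}\label{lem:mom}
The following bounds hold in $L^p(\P)$, uniformly in $p\ge2$ and in all the other parameters.
\begin{enumerate}[(a)]
\item The norm $\rp\cdot$ of any rescaling of $F^A$ is at most $Cp^{q/2}$.
\item If $A,A'\supset\{n<N\}$, then $d_\gamma(F^A,F^{A'})$ is at most $Cp^qN^{-\delta}$.
\item $\|W^{A,\ell,r,\omega}\|_\gamma$ is at most $Cp^{q/2}\jb\omega^{-\delta'}$.
\item If $H=\frac12$ and $A\subset\{n\ge N\}$, then $\rp{F^A}$ is at most $C\sqrt p\,N^{-\delta}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Under $\mathbf{(H_2)}$, a homogeneous multilinear polynomial of degree $k$ has $L^p$ norm at most $C_kp^{k/2}$ times the $\ell^2$ norm of its coefficients (see \cite[Chapter 3]{dlPG}). By Kolmogorov's criterion for rough paths \cite[Theorems 3.1 and 3.3]{FH}, whose constants remain bounded as $p\to\infty$, it suffices to bound the sums of squared coefficients of increments over an interval $[s,u]$ of length $h$.

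Let $w(n)=\jb n^{-2\alpha}$ on $\Z$. Expanding the products of cosines, we see that for $\int\psi\,\sigma_r^{A,\ell}$ this sum is at most $C\sum_kw^{*r}(k)|\hat\psi(k)|^2$. Now $w^{*r}(k)\le C\jb k^{1-2H}$ for $r\le q$, and the part of $w^{*q}(k)$ involving a frequency of modulus at least $N$ is at most $CN^{-2\delta}\jb k^{1-2H+2\delta}$. This is clear for $q=1$. For $q\geq2$ it follows from $\jb\cdot^{a-1}*\jb\cdot^{b-1}\le C\jb\cdot^{a+b-1}$, valid when $a,b>0$ and $a+b<1$. For the twisted path, the sum is therefore at most
\[C\sum_k\jb k^{1-2H}\min(h,|k-\omega|^{-1})^2\le C\min(h^{2H},\jb\omega^{1-2H}h)\le C\jb\omega^{-2\delta'}h^{2H-2\delta'}.\]
For the terms of $F^A$ involving a frequency at least $N$, it is at most $CN^{-2\delta}h^{2H-2\delta}$.

When $H=\frac12$ we also need the second level. Its diagonal entries are halves of squared increments. The other entries have coefficients $\iint_{s<s_1<s_2<u}\cos(ns_1)\cos(n's_2)$. By Bessel's inequality their squares sum to at most $Ch^2$. Integrating first in the variable that carries the frequency at least $N$, and applying Bessel's inequality in the other, we bound the sum over $\max(n,n')\ge N$ by $C\min(h^2,h/N)\le CN^{-4\delta}h^{2-4\delta}$.
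\end{proof}

By (b), $F^{<N}$ converges as a rough path. The limit is, by definition, the process $F$. It satisfies (a) and (b), and (R2) provides the solution of \eqref{eq:SDE}.

\subsection{Roadmap}

Fix $t\in(0,\pi)$ for the rest of the paper. Our goal is to bound $\E[\chi(X_t)e^{i\lambda v\cdot X_t}]$ for $\chi\in C_c^\infty(\U)$, $|v|=1$ and large $\lambda$. We proceed as follows.
\begin{enumerate}
\item We cut $[0,t]$ into $L$ cells, where $L$ is a small power of $\lambda$. Up to a negligible error, $X_t$ is a function of the step-$K$ signatures of the cells, that is, of $O(L)$ real variables.
\item We expand this function into characters, at the cost of a factor $e^{CL^2}$. By the bracket condition, only characters that oscillate quickly along one short bracket in the last cell contribute.
\item We show that each such character has expectation at most $e^{-L^3}$. To do so, we freeze all the variables except a sparse block, chosen according to the character, on which the phase is close to a sum of independent products.
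\end{enumerate}
It is essential that the exponent linking $L$ to $\lambda$ does not depend on $K$. This is what allows the error in the first step to be an arbitrary negative power of $\lambda$.

\section{Two tools}\label{sec:tools}

\subsection{Linear independence of iterated integrals}

We start from a small ball estimate, whose proof is deferred to Appendix \ref{app}.

\begin{Lemma}\label{lem:ball}
For every $p$, every interval $I\subset[0,\pi]$ and every $a>0$,
\[\P\Big[\inf_{|v|=1}\osc_I(v\cdot F)\le a|I|^H\Big]\le C_pa^p .\]
\end{Lemma}

\begin{Prop}\label{prop:indep}
Let $S$ be the signature of the rescaling of $F$ on $I$. Let $\mathcal N_I$ be the least constant such that $|\phi|\le\mathcal N_I\sup_{s\le1}|\phi(S_s)|$ for all linear forms $\phi$ on $\mathcal T$. Then every moment of $\mathcal N_I$ is bounded uniformly in $I$.
\end{Prop}

\begin{proof}
Choose $\gamma_0\le\gamma$ in $(\frac13,\frac12)$ and $\theta$ with $H<\theta<2\gamma_0$. Apply Lemma \ref{lem:ball} to the dyadic subintervals of $I$ of generation $j$, with $a2^{-j(\theta-H)}$ in place of $a$, and sum over $j$. This shows that the rescaled path satisfies the assumption of (R3), with all moments of $L_\theta^{-1}$ bounded.

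Let $|\phi|=1$, and put $Z^w_s=\phi(S_sw)$. Then $dZ^w=Z^{e_0w}ds+\sum_\ell Z^{e_\ell w}dx^\ell$ and $Z_0^w=\phi(w)$. Pick $w$ with $|\phi(w)|\ge c$. At most $K$ applications of (R3) give $c\le C\mathcal R^C\|\phi(S)\|_\infty^{c}$, where $\mathcal R$ can be taken independent of $\phi$ and has bounded moments, by (R1) and Lemma \ref{lem:mom}(a).
\end{proof}

\subsection{An exponential sum estimate}

The next lemma is our substitute for integration by parts. Let $L$ be a large integer, and let $M=L^{11}$. We denote by $\mathcal D$ the complex polydisc of radius $M^4$, in the dimension given by the context.

\begin{Lemma}\label{lem:sum}
Fix $p\ge1$. Let $\eta=(\eta_{\iota,j})_{\iota\le M,\,j\le p}$ be an array of variables satisfying $\mathbf{(H_2)}$, and let
\[P(\eta)=\sum_{\iota=1}^Mc_\iota\,\eta_{\iota,1}\cdots\eta_{\iota,p}+\sum_{j=1}^pP_j(\eta)+E(\eta)\]
be a real function such that
\begin{enumerate}[(i)]
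\item $L^{-3}\le|c_\iota|\le L^{-1/2}$ for all $\iota$;
\item $P_j$ does not depend on the $j$th column of $\eta$;
\item $E$ is a real polynomial with $|E|\le1$ on $\mathcal D$.
\end{enumerate}
Then $|\E[e^{iP(\eta)}]|\le e^{-L^4}$ for $L$ large.
\end{Lemma}

\begin{proof}
Let $\eta'$ be an independent copy of $\eta$. Let $\Delta_j$ be the difference obtained by replacing the $j$th column by its copy, and let $\Delta=\Delta_1\cdots\Delta_p$. Applying the Cauchy--Schwarz inequality $p$ times, we get $|\E e^{iP}|^{2^p}\le\E e^{i\Delta P}$. Moreover,
\[\Delta P=\sum_\iota c_\iota Z_\iota+\Delta E,\qquad Z_\iota=\prod_j(\eta_{\iota,j}-\eta'_{\iota,j}).\]
Let $\chi_\iota$ be the indicator that all entries in row $\iota$ of $\eta$ and $\eta'$ have modulus at most $M$. Inserting $\prod_\iota\chi_\iota$ changes the expectation by at most $CMe^{-cM^2}$. The variable $Z_\iota$ is symmetric, with variance bounded below and fourth moment bounded above. Hence $|\E[\chi_\iota e^{ic_\iota Z_\iota}]|\le\vartheta:=1-cL^{-6}$.

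The entire function $e^{i\Delta E}$ is bounded by $C$ on $\mathcal D$, so its Taylor coefficients of degree $k$ are at most $CM^{-4k}$. There are at most $(2pM)^k$ monomials of degree $k$. Each involves at most $k$ rows and is bounded by $M^k$ after the truncation. By independence of the rows,
\[\Big|\E\Big[e^{i\Delta P}\prod_\iota\chi_\iota\Big]\Big|\le C\sum_{k\ge0}(2pM)^kM^{-3k}\vartheta^{M-k}\le C\vartheta^M\le Ce^{-cL^5}.\qedhere\]
\end{proof}

\section{Fourier decay of the signatures}\label{sec:decay}

\subsection{Coordinates and statement of the estimate}

Fix a bracket length $r_0$. We choose parameters in the following order: a large integer $D_0$ depending on $(q,H)$; a large integer $D_1\geq r_0$ depending on $(q,H,r_0)$; an arbitrary $K\ge r_0$; a small $\varepsilon>0$; and a large integer $L$. We set
\[\tau=t/L,\quad t_k=k\tau,\quad N_0=L^{D_0},\quad\nu_0=N_0\tau,\quad\varrho=N_0^{-\delta/4},\quad R=L^\varepsilon .\]
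Two notations keep track of the losses.
\begin{itemize}
\item $a\lesssim a'$ means $a\le CR^Ca'$, where $C$ may depend on $K$ but not on $L$ or $\varepsilon$. We take $\varepsilon$ so small that each of the finitely many factors $CR^C$ that occur is at most $L^{1/4}$.
\item $a\prec a'$ means $a\lesssim L^{C_0}a'$, where $C_0$ depends only on $(q,H)$. We take $D_0$ so large that the quantities shown to be $\prec\varrho$ are at most $1/L$.
\end{itemize}
The $k$th \emph{cell} is $[t_{k-1},t_k]$, parametrised by $u=t_{k-1}+\tau s$ with $s\in[0,1]$. Within a cell, paths and signatures are always the rescaled ones.

In this section $F$ stands for a partial sum $F^{<N_\infty}$ with $N_\infty\ge e^{L^2}$, so that all paths are smooth. The estimates are uniform in $N_\infty$, and all the frequencies that we select are at most $e^{CL}$. Let $\bar F=F^{<N_0}$, and let $\mathcal F$ be the $\sigma$-algebra generated by the modes of frequency less than $N_0$. We denote by $S^k$ and $\bar S^k$ the signatures of $F$ and $\bar F$ in the $k$th cell.

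For $q=1$, we need coordinates that isolate the boundary terms created by the drift. Given finitely many modes with $n\ge1$ and coefficients $\eta_n^\ell$, let $h$ be their rescaled contribution to the path, and define $b$, with values in $\ga_1$, as follows:
\begin{equation}\label{eq:b}
\begin{aligned}
\dot h_s&=\tau^{1/2}\sum_{\ell,n}\eta_n^\ell(n\tau)^{\frac12-H}\cos(nu)\,e_\ell,\\
b_s&=\tau^{1/2}\sum_{\ell,n}\sum_{j<K}\eta_n^\ell(n\tau)^{-j-\frac12-H}\sin(nu+j\pi/2)\,e_{\ell,j}.
\end{aligned}
\end{equation}
Differentiation shows that $db=dh+[b,e_0]\,ds$.

\begin{Lemma}\label{lem:gauge}
Let $S^\circ$ and $S$ be the signatures of $x^\circ$ and $x^\circ+h$. Put $\psi(z)=e^z-(e^z-1)/z=z/2+O(z^2)$ and
\[\Gamma=\int_0^\cdot\Ad_{S^\circ}\big((e^{\ad_b}-1)\,dx^\circ+\psi(\ad_b)\,dh\big).\]
Then $e^{b_0}S_1e^{-b_1}=e^\rho S_1^\circ$, where $\rho=\log G_1\in\ga_2$ and $dG=G\,d\Gamma$, $G_0=1$.
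\end{Lemma}

\begin{proof}
For $S'=e^{b_0}Se^{-b}$ we have
\begin{align*}
(S')^{-1}dS'&=e^{\ad_b}(e_0\,ds+dx^\circ+dh)-\frac{e^{\ad_b}-1}{\ad_b}\,db\\
&=e_0\,ds+e^{\ad_b}dx^\circ+\psi(\ad_b)\,dh .
\end{align*}
Hence $G=S'(S^\circ)^{-1}$ solves the stated equation. Finally, $\Gamma$ takes values in $\ga_2$.
\end{proof}

If $q=1$, let $B_k\in\ga_1$ be the value at $u=t_k$ of the function $b$ built from all the $\xi_n^\ell$ with $N_0\le n<N_\infty$. If $q\ge2$, let $B_k=0$. We define $Y_k$ by
\begin{equation}\label{eq:coord}
S_1^k=e^{-B_{k-1}}e^{Y_k}\bar S_1^ke^{B_k}.
\end{equation}
Thus $Y_k\in\ga$, and $Y_k\in\ga_2$ if $q=1$, by Lemma \ref{lem:gauge}. Let
\[\Y=((B_k),(Y_k))\in\ga_1^{L+1}\times\ga_2^L\ \text{ if }q=1,\qquad \Y=(Y_k)\in\ga^L\ \text{ if }q\ge2 .\]
We write linear forms as $\zeta(\Y)=\sum_k\beta_k(B_k)+\sum_k\zeta_k(Y_k)$, and denote by $|\zeta|$ the largest modulus of a coefficient. Each basis bracket $U$ determines a \emph{terminal coordinate} of $\Y$. It is the $U$-coordinate of $B_L$ if $q=1$ and $U\in\ga_1$, and that of $Y_L$ otherwise. Let $\zeta_U$ be the coefficient of this coordinate in $\zeta$.

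\begin{Thm}\label{thm:decay}
There is an event $\mathcal G\in\mathcal F$, with $\P(\mathcal G^c)=O(L^{-\infty})$, on which the following hold.
\begin{enumerate}[(a)]
\item $|\bar S_1^k|\lesssim1$ for all $k$, and $\P[|\Y|_\infty>1\mid\mathcal F]\le e^{-L^4}$.
\item If $|\zeta|\le e^L$ and $|\zeta_U|\ge L^{D_1}$ for some basis bracket $U$ of length at most $r_0$, then
\[\big|\E[e^{i\zeta(\Y)}\mid\mathcal F]\big|\le e^{-L^3}.\]
\end{enumerate}
\end{Thm}

The proof occupies the rest of this section.

\subsection{Blocks and resonances}

A \emph{block at scale} $N\geq N_0$ is a possibly empty set of at most $2qM$ modes with frequencies in $[N,3qN]$. Its \emph{background}, marked by the superscript $\circ$, is obtained by setting the variables of the block to zero. We call the background \emph{regular} if
\begin{enumerate}[(T1)]
\item $d_\gamma(F^\circ,\bar F)\le N_0^{-\delta/2}$;
\item $\|W^{\circ,\ell,r,\omega}\|_\gamma\le N^{\delta/8}\jb\omega^{-\delta'}$ for all $\ell$, all $r\le q$ and all $|\omega|\le3q^2N$;
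\item the $e_{\ell,j}$-coordinate of each $B_k^\circ$ has modulus at most $\nu_0^{-j-1/4}$.
\end{enumerate}
Let $\mathcal B$ be the event that some block has an irregular background. To bound its probability, we use Lemma \ref{lem:mom}, optimised in $p$. We also use that the contribution of modes of frequency at least $N$ to the coordinate in (T3) is sub-Gaussian with parameter $C(N\tau)^{-j-H}$. It follows that $F$ itself satisfies (T1) and (T3) with half the bounds, outside probability $\exp(-N_0^{c_1})$, where $c_1=c_1(q,H)>0$. Likewise, outside probability $\exp(-N^{c_1})$, removing a given block at scale $N$ changes these quantities by at most the other half, and (T2) holds. There are at most $\exp(CM\log N)$ blocks at scale $N$. Therefore $\P(\mathcal B)\le e^{-L^5}$ if $D_0$ is large.

Let $\mathcal G$ be the event that $\P[\mathcal B\mid\mathcal F]\le e^{-L^4}$ and that, in each cell, the rescaling of $\bar F$ has norm at most $R$ and
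\begin{equation}\label{eq:indep}
|\phi|\le R\sup_{s\le1}|\phi(\bar S_s^k)|\qquad\text{for all }\phi\in\mathcal T^*.
\end{equation}
Markov's inequality, Lemma \ref{lem:mom} and Proposition \ref{prop:indep} give $\P(\mathcal G^c)=O(L^{-\infty})$. Here Proposition \ref{prop:indep} is applied to the infinite series, whose signatures differ from $\bar S^k$ by a quantity $\prec\varrho$, outside probability $O(L^{-\infty})$. Part (a) of Theorem \ref{thm:decay} follows from (R1), together with (T1) and (T3) for the empty block.

For part (b), we fix $\zeta$ and a realisation of the low modes in $\mathcal G$. We shall choose a block depending only on these data, and condition on all the variables outside it. At the cost of $e^{-L^4}$, we may assume that the background is regular. Then, in every cell,
\begin{equation}\label{eq:close}
\rp{x^\circ}\lesssim1,\qquad\sup_{s\le1}|S_s^\circ-\bar S_s|\prec\varrho,
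\end{equation}
where $x^\circ$ is the rescaled background. The phase $\zeta(\Y)$ is now a real polynomial in the variables $\eta$ of the block. We estimate it for complex $\eta\in\mathcal D$, all spaces being complexified.

Two lemmas guide the choice of the block. For $U$ in the domain of the $\zeta_k$, put
\[f_U(u)=\zeta_k(\Ad_{\bar S_s^k}U)\ \text{ on the $k$th cell},\qquad\|\zeta\|_U=\max_{k,w}|\zeta_k(\ad_wU)| .\]

\begin{Lemma}\label{lem:detect}
For $\omega\neq0$, we have $|\int_0^tf_U(u)e^{i\omega u}du|\prec\|\zeta\|_U|\omega|^{-\gamma}$. Moreover, for every integer $j$ there is an integer $1\le\kappa\le L^5$ such that
\[\Big|\int_0^tf_U(u)\sin(\kappa u+j\pi/2)\,du\Big|\ge L^{-3}\|\zeta\|_U .\]
\end{Lemma}

\begin{proof}
By \eqref{eq:Ad}, on each cell the $C^\gamma$ norm of $f_U$ in the variable $s$ is $\lesssim\|\zeta\|_U$. This gives the first claim. By \eqref{eq:Ad} and \eqref{eq:indep}, $\|\zeta\|_U\lesssim\|f_U\|_\infty$. Hence $f_U$ has constant sign and modulus at least $\|f_U\|_\infty/2$ on some interval of length $L^{-2}$.

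Take a smooth probability density $\varphi_1$ supported in this interval with $\|\varphi_1''\|_{L^1}\le CL^4$, and a fixed smooth probability density $\varphi_2$ supported in $(t,\pi)$. Expand $\varphi=\varphi_1-\varphi_2$ on $[0,\pi]$ in the functions $\sin(\kappa u+j\pi/2)$. There is no constant term, and the coefficients are at most $C\min(1,L^4\kappa^{-2})$. Their moduli sum to $O(L^2)$, and to $O(1/L)$ over $\kappa>L^5$. Since $|\int_0^tf_U\varphi|\ge\|f_U\|_\infty/2$, one of the integrals with $\kappa\le L^5$ has modulus at least $cL^{-2}\|f_U\|_\infty$.
\end{proof}

\begin{Lemma}\label{lem:plant}
Let $p=\max(2,q)$, $1\le\kappa\le L^5$ and $N\ge N_0$, and let $J\subset[N,2N]$ be an interval of length at least $cN$. There are distinct integers $(n_{\iota,j})_{\iota\le M,\,j\le p}$ with $n_{\iota,j}\in J$ for $j<p$ and
\begin{equation}\label{eq:plant}
n_{\iota,p}-n_{\iota,1}-\dots-n_{\iota,p-1}=\kappa,
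\end{equation}
such that every signed sum of between one and $p$ distinct entries has modulus at least $\sqrt N$, except for the sums \eqref{eq:plant} and their negatives.
\end{Lemma}

\begin{proof}
Choose the entries with $j<p$ one at a time, so that each non-trivial integer combination of them whose coefficients have $\ell^1$ norm at most $p^2$ has modulus at least $2\sqrt N$. Each step excludes at most $(CM)^{p^2}\sqrt N$ values, which is less than $|J|/2$. Define the last column by \eqref{eq:plant}. Up to an error $p\kappa\le\sqrt N$, a signed sum of at most $p$ distinct entries is such a combination. The combination is trivial only in the excepted cases.
\end{proof}

\subsection{The case $q\ge2$}

The noise letters generate the ideal $\ga$. By Lemma \ref{lem:detect}, there are thus $\ell$ and $\kappa\le L^5$ such that
\[A:=\int_0^tf_{e_\ell}(u)\cos(\kappa u)\,du\quad\text{satisfies}\quad|A|\ge cL^{-3}|\zeta| .\]
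Note that $\alpha>\frac14$. Choose an integer $N$ with $\tau^{-H}|A|N^{-q\alpha}\asymp1/L$. Then $|\zeta|N^{-q\alpha}\prec1$, and $N\ge N_0$ if $D_1$ is large. We take for block the modes $(\ell,n_{\iota,j})$ given by Lemma \ref{lem:plant}.

Before rescaling, $F-F^\circ$ is the sum, over the subsets $T$ of the block with $1\le|T|\le q$, of
\[\Big(\prod_{n\in T}n^{-\alpha}\eta_n\Big)\int_0^\cdot\sigma^{\circ,\ell}_{q-|T|}(u)\prod_{n\in T}\cos(nu)\,du\;e_\ell .\]
Expand the cosines into exponentials. The resonances \eqref{eq:plant} contribute
\[h^*=2^{1-q}\sum_\iota\prod_{j=1}^q\big(n_{\iota,j}^{-\alpha}\eta_{\iota,j}\big)\int_0^\cdot\cos(\kappa u)\,du\;e_\ell .\]
All the other integrals are twisted paths with $|\omega|\ge\sqrt N$. By (T2), their Hölder norms are at most $\varrho$. Put $z=qLM^5N^{-\alpha}$, so that $z\le\varrho$. On $\mathcal D$, we have $L\|h^*\|_\gamma\le Cz^q$, and the part of $L(F-F^\circ-h^*)$ of degree $j$ in $\eta$ has Hölder norm at most $\varrho z^j$.

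By Young's inequality, $\zeta(\Y)$ is a polynomial function of $F-F^\circ$ of bounded degree, whose $j$-linear term has norm $\lesssim L^{1+j}|\zeta|$. Consider its terms of degree at least $q$ in $\eta$, other than the first variation in the direction $h^*$. On $\mathcal D$, their sum is
\[\lesssim L|\zeta|z^q\varrho\prec\varrho .\]
In a cell, the first variation of the signature in a direction $h$ is $(\int_0^1\Ad_{S^\circ}dh)S_1^\circ$. By \eqref{eq:close}, the first variation of $\zeta(\Y)$ in the direction $h^*$ is therefore, up to an error $\prec\varrho$,
\[\sum_\iota c_\iota\eta_{\iota,1}\cdots\eta_{\iota,q},\qquad c_\iota=2^{1-q}\tau^{-H}A\prod_jn_{\iota,j}^{-\alpha},\qquad|c_\iota|\asymp1/L .\]
Finally, every monomial of degree less than $q$ omits a column. Lemma \ref{lem:sum} applies with $p=q$, and proves Theorem \ref{thm:decay} for $q\ge2$.

\subsection{The case $q=1$: a normal form}

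At frequency $N$, each drift letter in the innermost bracket costs a factor $(N\tau)^{-1}$. We measure this with a filtration. For $0\le j\le K$, let $\gb_j$ be the ideal of $\gl$ generated by the brackets $[e_{\ell,j'},e_{\ell'}]$ with $j'\le j$ and $\ell,\ell'\geq 1$, and let $\gb_{-1}=0$. Since right-normed brackets span $\gl$, every bracket of length at most $j$ in $\ga_2$ belongs to $\gb_j$. In particular, $\gb_K=\ga_2$. As $\ad_{e_0}$ is a derivation, an induction on $j+j'$ gives
\begin{equation}\label{eq:swap}
[e_{\ell,j},e_{\ell',j'}]\equiv(-1)^{j'}[e_{\ell,j+j'},e_{\ell'}]\mod\gb_{j+j'-1}
\end{equation}
for $j+j'\le K$; for larger $j+j'$ the bracket vanishes. For $\nu\ge1$ and $y\in\ga_2$, set
\[|y|_\nu=\inf\Big\{\sum_j\nu^j|y_j|:y=\sum_jy_j,\ y_j\in\gb_j\Big\},\]
\[\mu_j=\max_k\|\zeta_k|_{\gb_j}\|,\qquad\mu(\nu)=\max_j\mu_j\nu^{-j}.\]
Then, uniformly in $\nu$ and for all $x\in\gl$,
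\begin{equation}\label{eq:norm}
|\zeta_k(y)|\le\mu(\nu)|y|_\nu,\qquad|[x,y]|_\nu\le C|x|\,|y|_\nu,\qquad|y|\le|y|_\nu .
\end{equation}

Consider a block at scale $N$ with regular background. Put $\nu=N\tau$, and let $h,b$ be given by \eqref{eq:b}, with $\eta\in\mathcal D$. With $\varsigma=2M^5\nu^{-H-1/2}$, the coordinates of $b$ satisfy
\begin{equation}\label{eq:bsize}
|b^{\ell,j}|\le\varsigma\nu^{-j},\qquad|\dot b^{\ell,j}|\le C\varsigma\nu^{1-j},\qquad|\dot h|\le C\varsigma\nu .
\end{equation}
Observe that $\varsigma\nu\prec1$ and $\varsigma\nu^{1/2}\le1$.

\begin{Lemma}\label{lem:normal}
In each cell, the element $\rho$ of Lemma \ref{lem:gauge} can be written as $\rho_1+\rho_2+\rho_3$, where $\rho_1$ is linear in $\eta$, $\rho_2=\frac12\int_0^1\Ad_{S^\circ}[b,\dot h]\,ds$ and, on $\mathcal D$,
\[|\rho_1|_\nu\prec\nu^{-H-0.4},\qquad|\rho_2|_\nu\prec\nu^{-2H},\qquad|\rho_3|_\nu\prec\nu^{-2H-0.4}.\]
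\end{Lemma}

\begin{proof}
We use only the Hölder exponent $\gamma=0.49$, and measure $\ga_2$ by $|\cdot|_\nu$. Call an interval $[s,s']$ short if $s'-s\le1/\nu$. Repeated bisection gives the following principle. Suppose that $|\Xi_{s,s'}|\le a(s'-s)^{2\gamma}$ on short intervals, and that $|\Xi_{s,s'}-\Xi_{s,s''}-\Xi_{s'',s'}|\le a(s'-s)^{2\gamma}$ whenever $s<s''<s'$. Then, on all intervals,
\begin{equation}\label{eq:bisect}
|\Xi_{s,s'}|\le Ca\,\nu^{0.02}(s'-s)^{2\gamma}.
\end{equation}

\emph{Short intervals.} Take a basis adapted to the flag $(\gb_j)$ and normalised for $|\cdot|_\nu$. By \eqref{eq:Ad}, \eqref{eq:norm} and \eqref{eq:bsize}, each coordinate of $\Gamma$ is the sum of a function with derivative $\lesssim\varsigma^2\nu$ and of boundedly many integrals $\int\varphi\,dI$. Here $|\varphi|+\nu^{-1}|\dot\varphi|\lesssim\varsigma$, and $I$ is an iterated integral of the background. By (R1) and Chen's relation, any two such iterated integrals satisfy $|I_{s,s'}|\lesssim(s'-s)^\gamma$ and $|\int_s^{s'}I_{s,\cdot}\,d\tilde I|\lesssim(s'-s)^{2\gamma}$. Integrating by parts to remove the weights $\varphi$, we obtain on short intervals
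\begin{equation}\label{eq:short}
|\Gamma_{s,s'}|\lesssim\varsigma(s'-s)^\gamma,\qquad\Big|\int_s^{s'}\Gamma_{s,\cdot}\otimes d\Gamma\Big|\lesssim\varsigma^2(s'-s)^{2\gamma}.
\end{equation}

\emph{The linear part.} The part of $\Gamma$ that is linear in $\eta$ is $\Gamma'=\int\Ad_{S^\circ}dZ$, where $Z=\int[b,dx^\circ]$. By (T2) with $r=1$, $\|Z\|_\gamma\prec\varsigma\nu^{0.01}$. Let $\Xi_{s,s'}=\Gamma'_{s,s'}-\Ad_{S_s^\circ}Z_{s,s'}$. The same integration by parts bounds it by $\lesssim\varsigma(s'-s)^{2\gamma}$ on short intervals, and its additivity defect is $\prec\varsigma\nu^{0.01}(s'-s)^{2\gamma}$. By \eqref{eq:bisect}, $\|\Gamma'\|_\gamma\prec\varsigma\nu^{0.03}$. We take $\rho_1=\Gamma_1'$.

\emph{The other terms.} On a short interval, the integral of $\Ad_{S^\circ}(e^{\ad_b}-1-\ad_b)\,dx^\circ$ is $\lesssim\varsigma^2(s'-s)^\gamma$. Summing over short intervals, we find that its Hölder norm on $[0,1]$ is $\lesssim\varsigma^2\nu^{0.51}$. The term containing $\psi$ has Lipschitz norm $\lesssim\varsigma^2\nu$, and its value at time $1$ differs from $\rho_2$ by $\lesssim\varsigma^3\nu$. Consequently,
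\[\|\Gamma\|_\gamma\prec\varsigma\nu^{0.03},\qquad|\rho_2|_\nu\lesssim\varsigma^2\nu,\qquad|\Gamma_1-\rho_1-\rho_2|_\nu\prec\varsigma^2\nu^{0.51}.\]
Applying \eqref{eq:bisect} to the second iterated integral of $\Gamma$, by means of \eqref{eq:short} and Chen's relation, we get $\rp\Gamma\prec\varsigma\nu^{0.04}$. In particular $\rp\Gamma\le1$. The Chen--Strichartz formula expresses $\rho-\Gamma_1$ as a finite sum of bracketed iterated integrals of $\Gamma$ of order at least two. By (R1) and \eqref{eq:norm}, $|\rho-\Gamma_1|_\nu\prec\varsigma^2\nu^{0.08}$. Since $\varsigma\prec\nu^{-H-1/2}$, the three bounds follow.
\end{proof}

Write $b^k$ for the value of $b$ at $u=t_k$, so that $B_k=B_k^\circ+b^k$, and put $g_k=e^{B_k^\circ+b^k}e^{-b^k}$. By \eqref{eq:coord} and Lemma \ref{lem:gauge}, in the $k$th cell,
\begin{equation}\label{eq:Yk}
e^{Y_k}=g_{k-1}\,e^\rho\,S_1^\circ\,g_k^{-1}\,\bar S_1^{-1}.
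\end{equation}

\subsection{The case $q=1$: end of the proof}

We distinguish two cases, according to the size of $\zeta$ on $\ga_2$.

\paragraph{First case: $\mu(\nu_0)\nu_0^{-2H}\ge L^4$.}
Here we use resonant pairs. Choose $\nu_1\ge\nu_0$ with $\mu(\nu_1)\nu_1^{-2H}=L^4$, and $j_1$ with $\mu(\nu_1)=\mu_{j_1}\nu_1^{-j_1}$. Some generator $U'=[e_{\ell,j_2},e_{\ell'}]$ of $\gb_{j_1}$, with $j_2\le j_1$, satisfies $\|\zeta\|_{U'}\ge c\mu_{j_1}$. Let $\kappa$ be given by Lemma \ref{lem:detect} for $U'$ and $j_2$, and put
\[A_j=\int_0^tf_{[e_{\ell,j},e_{\ell'}]}(u)\sin(\kappa u+j\pi/2)\,du,\qquad \mathsf c(x)=\frac12\sum_jA_jx^{-j-2H}.\]
Then $\max_j|A_j|\nu_1^{-j-2H}\ge cL$. We can thus choose an integer $N$ such that $\nu=N\tau\ge\nu_1$ and $\max_j|A_j|\nu^{-j-2H}\asymp1/L$. By monotonicity,
\begin{equation}\label{eq:crit}
\mu(\nu)\nu^{-2H}\le L^4 .
\end{equation}
By equivalence of norms on polynomials of bounded degree, $|\mathsf c(n\tau)|\asymp1/L$ for all $n$ in some interval $J\subset[N,2N]$ of length $cN$. Apply Lemma \ref{lem:plant} to $J$, and take for block the rows of modes $(\ell',n_{\iota,1})$, $(\ell,n_{\iota,2})$.

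Set $\Pi_k=\log(g_{k-1}S_1^\circ g_k^{-1}\bar S_1^{-1})$. This is an $\ga_2$-valued polynomial in $(b^{k-1},b^k)$, and $|\Pi_k|\prec\varrho$ on $\mathcal D$. By \eqref{eq:Yk} and the Baker--Campbell--Hausdorff formula,
\[Y_k=\Pi_k+T_k\rho+O(|\rho|_\nu^2),\qquad T_k=\frac{\ad_{\Pi_k}}{e^{\ad_{\Pi_k}}-1}\Ad_{g_{k-1}},\]
with the error measured in $|\cdot|_\nu$. For the associated operator norm, \eqref{eq:norm} gives $\|T_k-1\|\prec\varrho$ and $\|T_k-T_k|_{\eta=0}\|\lesssim\varsigma$. We now use Lemma \ref{lem:normal}, \eqref{eq:close} and \eqref{eq:crit} to obtain
\begin{equation}\label{eq:phase}
\zeta(\Y)=\sum_k\zeta_k(\Pi_k)+(\text{an affine function of }\eta)+Q(\eta)+E(\eta),
\end{equation}
where $|E|\prec\varrho$ on $\mathcal D$ and $Q=\frac12\sum_k\int_0^1\zeta_k(\Ad_{\bar S^k}[b,\dot h])\,ds$.

Let us compute $Q$. By \eqref{eq:b}, an ordered pair of modes $(l,n)$, $(l',n')$ contributes $\eta_n^l\eta_{n'}^{l'}$ times
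\[\frac12\sum_j(n\tau)^{-j-\frac12-H}(n'\tau)^{\frac12-H}\int_0^tf_{[e_{l,j},e_{l'}]}(u)\sin(nu+j\pi/2)\cos(n'u)\,du .\]
The terms in which the two modes coincide involve one column only. In the others, we split the trigonometric product into the frequencies $n\pm n'$. By Lemma \ref{lem:detect} and \eqref{eq:crit}, the frequencies of modulus at least $\sqrt N$ contribute $\prec\varrho$ on $\mathcal D$. There remain the frequencies $\pm\kappa$, which come from the two orderings of each row. These two contributions add up. Indeed,
\[\sin(-\kappa u+j\pi/2)=(-1)^{j+1}\sin(\kappa u+j\pi/2),\]
while $[e_{\ell',j},e_\ell]\equiv(-1)^{j+1}[e_{\ell,j},e_{\ell'}]$ modulo $\gb_{j-1}$, by \eqref{eq:swap}. The terms in $\gb_{j-1}$ gain a factor $1/\nu$, and replacing $n_{\iota,2}$ by $n_{\iota,1}$ in the powers causes a relative error $O(\kappa/N)$. Hence, up to terms involving one column and an error $\prec\varrho$,
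\[Q(\eta)=\sum_\iota\mathsf c(n_{\iota,1}\tau)\,\eta_{\iota,1}\eta_{\iota,2}.\]

It remains to remove the first sum in \eqref{eq:phase}, which need not be small. Each $\zeta_k(\Pi_k)$ is a real polynomial of bounded degree in the boundedly many variables $(b^{k-1},b^k)$, with coefficients $\lesssim e^L$. After multiplication by a fixed cut-off equal to $1$ on the unit cube, $e^{i\zeta_k(\Pi_k)}$ has a Fourier transform of $L^1$ norm at most $e^{CL}$. The cut-offs equal $1$ when $\eta\in\mathcal D$, which fails with probability at most $e^{-L^4}$. Since the $b^k$ are linear in $\eta$, Fourier inversion replaces the first sum by a linear function of $\eta$, at the total cost of a factor $e^{CL^2}$. Lemma \ref{lem:sum} with $p=2$ then bounds the expectation by $e^{CL^2-L^4}$, as required.

\paragraph{Second case: $\mu(\nu_0)\nu_0^{-2H}<L^4$.}
Here we use the boundary terms. We have $\mu_{r_0}\le L^4\nu_0^{r_0+2}$. If $D_1$ is large, the bracket $U$ therefore cannot lie in $\ga_2$, and $U=e_{\ell,j_0}$ with $j_0<r_0$. The coefficient of $\xi_n^\ell$ in $\sum_k\beta_k(B_k)$ is
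\[c_n=\tau^{1/2}\sum_{k,j}\beta_k(e_{\ell,j})(n\tau)^{-j-\frac12-H}\sin(nk\tau+j\pi/2).\]
We discard the pairs $(k,j)$ with $k=0$ and $j$ even, which contribute nothing. Choose an integer $N$ such that, with $\nu=N\tau$,
\[\tau^{1/2}\max_{k,j}|\beta_k(e_{\ell,j})|\nu^{-j-\frac12-H}\asymp L^{-2}.\]
Then $\nu^{r_0+1}\ge L^{D_1}$, and in particular $N\geq N_0$.

For $N\le n<2N$, we can write $c_n=\sum_{|k|\le L}\varphi_k(n/N)e^{ink\tau}$. Each $\varphi_k(x)$ is a combination of the powers $x^{-j-1/2-H}$, $j<K$, and the largest coefficient over all $k$ has modulus $\asymp L^{-2}$. Thus $|c_n|\le C/L$. Because $t<\pi$, the points $k\tau$, $|k|\le L$, are $c/L$-separated modulo $2\pi$. Summing the cross terms by parts, we get
\[\frac1N\sum_{N\le n<2N}c_n^2\ge cL^{-4}-CL^{-4}\,\frac{L^3}N\ge c'L^{-4}.\]
It follows that $|c_n|\ge L^{-3}$ for at least $cNL^{-2}$ values of $n$. We take $M$ of the corresponding modes $(\ell,n)$ for block.

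We claim that the $Y_k$ hardly depend on this block. Write $g_k=e^{y_k}e^{B_k^\circ}$. Then $y_k$ is a sum of terms obtained by applying $\ad_{B_k^\circ}$ and $\ad_{b^k}$ to $[B_k^\circ,b^k]$. By (T3), \eqref{eq:swap} and \eqref{eq:bsize}, $|y_k|_{\nu_0}\lesssim\varsigma$. Also $|\rho|_{\nu_0}\le|\rho|_\nu\prec\nu^{-0.9}$, by Lemma \ref{lem:normal}. The right-hand side of \eqref{eq:Yk} depends on $\eta$ only through $y_{k-1}$, $\rho$ and $y_k$. Hence \eqref{eq:norm} gives, on $\mathcal D$,
\[\Big|\sum_k\zeta_k\big(Y_k(\eta)-Y_k(0)\big)\Big|\prec\mu(\nu_0)\nu^{-0.9}\prec\nu_0^2\nu^{-0.9}.\]
This is at most $1$ if $D_1$ is large in terms of $(q,H,r_0)$. Lemma \ref{lem:sum} applies with $p=1$, and the proof of Theorem \ref{thm:decay} is complete. \qed

\section{Existence and smoothness of the density}\label{sec:density}

Let $\mathcal J$ be the supremum, over $s\in[0,t]$, of the Lipschitz constant of the flow of \eqref{eq:SDE} from time $s$ to time $t$. It is almost surely finite. For smoothness, we use the following condition.
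\begin{center}
$\mathbf{(H_3)}$ $\E[\mathcal J^a]<\infty$ for some $a>0$.
\end{center}

\begin{Thm}\label{thm:main}
Let $F$ be given by \eqref{eq:F}, with $q\ge1$ and $H\in(\frac12,1)$, or with $(q,H)=(1,\frac12)$. Assume $\mathbf{(H_1)}$ and $\mathbf{(H_2)}$. Let $X$ solve \eqref{eq:SDE}, and let $0<t<\pi$.
\begin{enumerate}[(a)]
\item The restriction of the law of $X_t$ to the Hörmander set $\U$ is absolutely continuous.
\item If $\mathbf{(H_3)}$ holds, its density belongs to $C^\infty(\U)$.
\item Hypothesis $\mathbf{(H_3)}$ holds if $q=1$, and also if $V_1,\dots,V_m$ are constant.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $\chi\in C_c^\infty(\U)$ have small support. There are $r_0$ and $c>0$ such that, for each unit vector $v$, some basis bracket $U$ of length at most $r_0$ satisfies $|v\cdot V_U|\ge c$ on a fixed neighbourhood of this support. For large $\lambda$, put
\[L=\lfloor\lambda^{1/(4D_1)}\rfloor .\]
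Recall that $D_1$ does not depend on $K$. All the estimates below are uniform in $v$.

\emph{Step 1: the Euler scheme.} Give weight $1$ to $e_0$ and weight $H$ to the noise letters, and let $\|w\|$ be the total weight of a word or bracket $w$. Starting from $x_0$, define
\begin{equation}\label{eq:euler}
x_k=x_{k-1}+\sum_{1\le|w|\le K}\tau^{\|w\|}(S_1^k)^w\,V_w\mathrm{Id}(x_{k-1}),\qquad1\le k\le L .
\end{equation}
Outside probability $O(\lambda^{-\infty})$, the rescaling of $F$ on every cell has norm at most $R$. On that event, (R2) and a telescoping sum along the exact flow give
\begin{equation}\label{eq:error}
|X_t-x_L|\le C\mathcal JL^{2-K/2}.
\end{equation}

\emph{Step 2: Fourier decay for the scheme.} We show that, for each $K\geq r_0$ and uniformly over $\mathcal F$-measurable variables $\Theta$ with $|\Theta|\le1$,
\begin{equation}\label{eq:scheme}
\E[\Theta\chi(x_L)e^{i\lambda v\cdot x_L}]=O(\lambda^{-\infty}).
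\end{equation}
It suffices to prove this for $F^{<N_\infty}$, uniformly in $N_\infty$, and to let $N_\infty\to\infty$. Fix the low modes in $\mathcal G$. Formulas \eqref{eq:coord} and \eqref{eq:euler} express $x_L$ as a function $x_L(y)$ of the value $y$ of $\Y$. Let $\theta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put
\[g(y)=\chi(x_L(y))\,e^{i\lambda v\cdot x_L(y)}\prod_j\theta(y_j).\]
By Theorem \ref{thm:decay}(a), it is enough to bound $\E[g(\Y)\mid\mathcal F]$.

Let $z$ be the terminal coordinate associated with $U$, and freeze the other coordinates in $[-2,2]$. Only $S_1^L$ depends on $z$. By \eqref{eq:coord}, $S_1^L(z)-S_1^L(0)$ equals $zU$ plus words of weight at least $\|U\|+H$, whose coefficients are polynomials in $z$ of bounded degree and size $\lesssim1$. Therefore, in $C^k([-2,2])$ for every $k$,
\[x_L(z)=x_L(0)+\tau^{\|U\|}\big(zV_U(x_{L-1})+o(1)\big).\]
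Moreover $x_L(z)=x_{L-1}+o(1)$. So either $g$ vanishes for all $z$, or $|v\cdot V_U(x_{L-1})|\ge c$. We have $\lambda\tau^{\|U\|}\ge c\lambda^{3/4}$ and $L^{D_1}\le\lambda^{1/4}$. Repeated integration by parts in $z$ thus shows that the Fourier transform of $g$ in this variable is $O(\lambda^{-\infty})$ at frequencies of modulus at most $2L^{D_1}$. Consequently, applying the multiplier $1-\theta(\zeta_U/L^{D_1})$ to $g$ gives a function $g'$ with $\|g-g'\|_\infty=O(\lambda^{-\infty})$.

For $|y|_\infty\le2$, each step of \eqref{eq:euler} is $2$-Lipschitz in $x_{k-1}$. Hence $g$ has Lipschitz constant at most $CL\lambda2^L$. Take a Schwartz probability density on $\R$ whose Fourier transform is supported in $[-1,1]$, and rescale it to width $e^{-L}$. Let $g''$ be the convolution of $g'$ with this density in every variable. As convolution does not increase the supremum norm,
\[\|g-g''\|_\infty\le CL^2\lambda(2/e)^L+\|g-g'\|_\infty=O(\lambda^{-\infty}).\]
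The Fourier transform of $g''$ is supported in $\{|\zeta|\le e^L,\ |\zeta_U|\ge L^{D_1}\}$, and is bounded by $\|g\|_{L^1}\le e^{CL}$. There are $O(L)$ variables, so its $L^1$ norm is at most $e^{CL^2}$. Theorem \ref{thm:decay}(b) now gives $|\E[g''(\Y)\mid\mathcal F]|\le e^{CL^2-L^3}$, which proves \eqref{eq:scheme}.

\emph{Step 3: proof of (b).} Given $A>0$, we have $\mathcal J\le\lambda^{A/a}$ outside probability $O(\lambda^{-A})$. Take $K$ so large that the right-hand side of \eqref{eq:error} is then $O(\lambda^{-A-1})$. By \eqref{eq:scheme} with $\Theta=1$, $\E[\chi(X_t)e^{i\lambda v\cdot X_t}]=O(\lambda^{-A})$. As $A$ is arbitrary, the product of $\chi$ and the law of $X_t$ has a smooth density.

\emph{Step 4: proof of (a).} Let $\Omega_j$ be the event that $\rp{F^{<1}}\le j$ and that $d_\gamma(F^{<n},F^{<2n})\le jn^{-\delta/2}$ for all powers $n$ of $2$. By Lemma \ref{lem:mom}(b), these events increase to an event of probability one. By (R2), $\mathcal J$ is bounded on each of them. Let $\Theta$ be the indicator of the event obtained by keeping only the constraints with $2n\le N_0$. It is $\mathcal F$-measurable, and $\E|\Theta-\mathbf 1_{\Omega_j}|=O(\lambda^{-\infty})$. Arguing as in Step 3, we find that the image of $\mathbf 1_{\Omega_j}\P$ under $X_t$ has a smooth density on $\U$. Letting $j\to\infty$ proves (a).

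\emph{Step 5: proof of (c).} If $V_1,\dots,V_m$ are constant, Gronwall's lemma bounds $\mathcal J$ by a constant. Let now $q=1$. If $H>\frac12$, then $\rp F$ is sub-Gaussian and $1/\gamma<2$, so (R2) gives $\mathbf{(H_3)}$. If $H=\frac12$, take $x\geq1$ and $N=\lceil x^2\rceil$, and split $F=F^{<N}+F^{\ge N}$. Outside probability $e^{-x}$,
\[\|F^{<N}\|_{1\text{-var}}\le C\Big(\sum_{\ell,\,n<N}(\xi_n^\ell)^2\Big)^{1/2}\le Cx .\]
By Lemma \ref{lem:mom}(d), $\P[\rp{F^{\ge N}}>x^\gamma]\le C\exp(-cx^{2\gamma+4\delta})$, and $2\gamma+4\delta>1$. Hence (R2) yields $\P[\log\mathcal J>Cx]\le Ce^{-cx}$, which implies $\mathbf{(H_3)}$.
\end{proof}

\begin{Rmk}
As in \cite{Hor}, the bracket condition is used at the point where the density is evaluated. We make no claim under a bracket condition at $x_0$ alone. For $q\ge2$ and general multiplicative noise, we do not know whether $\mathbf{(H_3)}$ can be removed from part (b).
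\end{Rmk}

\section{Application: Wiener's series with random signs}\label{sec:wiener}

We now take $(q,H)=(1,\frac12)$, so that
\begin{equation}\label{eq:wiener}
F_t^\ell=\xi_0^\ell\,t+\sum_{n\ge1}\xi_n^\ell\,\frac{\sin(nt)}n .
\end{equation}
This is a Brownian motion on $[0,\pi]$ when the coefficients are Gaussian, with variance $1/\pi$ for $n=0$ and $2/\pi$ for $n\ge1$.

\begin{Cor}\label{cor:wiener}
Assume $\mathbf{(H_1)}$ and $\U=\R^d$, and let $0<t<\pi$. For all coefficients satisfying $\mathbf{(H_2)}$, and in particular for independent random signs, the solution of \eqref{eq:SDE} driven by \eqref{eq:wiener} has a $C^\infty$ density at time $t$. If the law of each coefficient converges weakly, with $c_0$ fixed, then the densities converge locally uniformly, together with all their derivatives.
\end{Cor}

\begin{proof}
The first assertion is contained in Theorem \ref{thm:main}. The constants in its proof depend on the laws only through $c_0$, so the densities are bounded in $C^k_{\mathrm{loc}}$ for every $k$. Each $F^{<N}$ converges in law. By Lemma \ref{lem:mom}(b) and (R2), so does $X_t$. The Arzelà--Ascoli theorem concludes the proof.
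\end{proof}

The restriction $t<\pi$ cannot be dropped, since $F_\pi=\pi\xi_0$. Our last result shows that Corollary \ref{cor:wiener} covers a noise with no conditional randomness at all.

\begin{Prop}\label{prop:szego}
Let the coefficients in \eqref{eq:wiener} be independent symmetric signs, and let $I\subset(0,\pi)$ be a non-empty open interval. The increments of $F$ on $I$ almost surely determine $F$ on $[0,\pi]$.
\end{Prop}

\begin{proof}
We may assume that $m=1$. Almost surely, $\xi$ is not constant along any infinite arithmetic progression. Suppose that such a sequence $\xi$ and another sign sequence $\xi'$ give the same increments on $I$. Put $d_n=\xi_n-\xi_n'\in\{0,\pm2\}$ and $\varphi(z)=\sum_nd_nz^n$. The real part of $\varphi$ is the Poisson integral of the distribution $\sum_nd_n\cos(ns)$, which vanishes on $I$. By Schwarz reflection, $\varphi$ extends analytically across an arc of the unit circle.

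Szegő's theorem \cite{Sz} states that a power series whose coefficients take finitely many values, and which has such an extension, has eventually periodic coefficients. Now $d_n\ne0$ forces $\xi_n=d_n/2$, so the periodic part must vanish. Then $\sum_nd_n\cos(ns)$ is a trigonometric polynomial that vanishes on $I$, and $\xi=\xi'$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:ball}}\label{app}

We may assume that $a$ is small. By Lemma \ref{lem:mom}(a), $\osc_IF\le a^{-1}|I|^H$ outside probability $C_pa^p$. An $a^2$-net of the unit sphere has $O(a^{-2m})$ points. It therefore suffices to prove the estimate for a fixed unit vector $v$. Choose $\ell$ with $|v_\ell|\ge m^{-1/2}$.

Let $k$ be large, $\omega=\lceil k/|I|\rceil$ and $\varsigma=\omega^{1/2-\alpha}$. With $\xi'$ an independent copy of $\xi$, put
\[G_j(s)=\sum_{j\omega\le n<(j+1)\omega}n^{-\alpha}(\xi_n^\ell-\xi_n'^{\,\ell})\cos(ns),\qquad W=\prod_{j=1}^qG_j,\qquad Z=\int_{\inf I}^\cdot W .\]
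We use the decoupling argument of \cite{CTV}. Resampling or not each of the $q$ frequency bands produces $2^q$ copies of $v\cdot F$, whose alternating sum has derivative $v_\ell W$. By $q$ applications of the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:decouple}
\P[\osc_I(v\cdot F)\le x]^{2^q}\le\P[\osc_IZ\le2^q\sqrt m\,x].
\end{equation}

Let $Q=\int_IW^2$. If $|\sin s|\ge2/\omega$, the sum of $\cos^2(ns)$ over each band is at least $\omega/4$, so $\E G_j(s)^2\ge c\varsigma^2$. This holds on at least half of $I$, whence $\E Q\ge c\varsigma^{2q}|I|$. Next,
\[Q-\E Q=\sum_{j=1}^q\int_Iw_j\,(G_j^2-\E G_j^2),\qquad w_j=\prod_{j'<j}G_{j'}^2\prod_{j'>j}\E G_{j'}^2 .\]
Given $w_j$, the $j$th term is a centred quadratic form in independent sub-Gaussian variables. By Bessel's inequality, its squared Hilbert--Schmidt norm is at most $C\varsigma^4\omega^{-1}\int_Iw_j^2$. The Hanson--Wright inequality \cite{RV} bounds the $L^p$ norm of such a form by $C_p$ times its Hilbert--Schmidt norm. Since $\|G_j(s)\|_{L^p}\le C_p\varsigma$, we obtain
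\[\|Q-\E Q\|_{L^p}\le C_p\varsigma^{2q}|I|k^{-1/2}.\]
Thus $Q\ge c\varsigma^{2q}|I|$ outside probability $O(k^{-\infty})$.

On the other hand, an integration by parts gives
\[Q\le\osc_IZ\cdot\Big(|W(\sup I)|+\int_I|\dot W|\Big).\]
The last factor has $L^p$ norm at most $C_p\varsigma^qk$, so it is at most $\varsigma^qk^2$ outside probability $O(k^{-\infty})$. As $\varsigma^q=\omega^{1-H}\ge|I|^{H-1}$, we conclude that $\osc_IZ\ge c|I|^Hk^{-2}$ outside probability $O(k^{-\infty})$. It remains to apply \eqref{eq:decouple} with $x=a|I|^H$ and $k$ a small multiple of $a^{-1/2}$. \qed

\end{document}
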